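\documentclass[11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\X}{\mathbb X}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cG}{\mathcal G}
\newcommand{\cL}{\mathcal L}
\newcommand{\D}{\,\mathrm d}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Cov}{Cov}
\DeclareMathOperator{\spn}{span}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\begin{document}

\title[Uniqueness of quadratic and multi-wave solitons]
{Uniqueness and Nondegeneracy of Quadratic and Multi-Wave Solitons
with Anisotropic Dispersion}
\author{Claude}
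\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the system
$-\operatorname{div}(A_j\nabla u_j)+\omega_ju_j=\prod_{i\ne j}u_i$,
$1\le j\le q$, has exactly one positive finite energy solution on
$\mathbb R^d$ up to translations, and that this solution is
nondegenerate. The positive definite matrices $A_j$, the frequencies
$\omega_j>0$, the number $q\ge3$ and the subcritical dimension $d$ are
arbitrary. In particular, the result covers second-harmonic and
three-wave solitons for $1\le d\le5$.
\end{abstract}

\maketitle
{\small\tableofcontents}

\section{Introduction and main results}

\subsection{Introduction}

The subject of this paper is the elliptic system
\begin{equation}\label{eq:sys}
-\dv(A_j\nabla u_j)+\omega_ju_j=\prod_{i\ne j}u_i
\quad\text{in }\R^d,\qquad j=1,\dots,q.
\end{equation}
Throughout, the $A_j$ are symmetric positive definite $d\times d$
matrices, the $\omega_j$ are positive numbers, and
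\begin{equation}\label{eq:sub}
q\ge3,\qquad d\ge1,\qquad (d-2)q<2d.
\end{equation}

For $q=3$, condition \eqref{eq:sub} reads $d\le5$, and \eqref{eq:sys}
describes the solitons of the three-wave interaction system
\begin{equation}\label{eq:3w}
\begin{aligned}
i\partial_t\psi_1+\dv(A_1\nabla\psi_1)&=-\bar\psi_2\psi_3,\\
i\partial_t\psi_2+\dv(A_2\nabla\psi_2)&=-\bar\psi_1\psi_3,\\
i\partial_t\psi_3+\dv(A_3\nabla\psi_3)-\beta\psi_3&=-\psi_1\psi_2.
\end{aligned}
\end{equation}
They have the form
$(e^{i\omega_1t}u_1,e^{i\omega_2t}u_2,e^{i(\omega_1+\omega_2)t}u_3)$,
with $\omega_3=\omega_1+\omega_2+\beta$. When the first two waves
coincide, one obtains the system of second-harmonic generation
\begin{equation}\label{eq:shg}
-\dv(A\nabla u)+\omega u=uv,\qquad -\dv(A'\nabla v)+\omega'v=u^2.
\end{equation}
These are the basic models of optics in quadratic, or $\chi^{(2)}$,
media. We refer to Kanashov and Rubenchik \cite{KR} and to the survey
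\cite{BDST}; for their use in plasma physics see \cite{CCO}. In the
study of spatiotemporal solitons, or light bullets \cite{Mal}, one has
$d=3$, and one of the three variables is a retarded time. The ratio of
dispersion to diffraction varies from wave to wave. The matrices are
then not proportional, and no change of variables makes the system
isotropic.

A \emph{positive solution} of \eqref{eq:sys} is a weak solution
$u=(u_1,\dots,u_q)$ in $\X=H^1(\R^d)^q$ whose components are
nonnegative and not identically zero. Put
\[
H_j=-\dv(A_j\nabla)+\omega_j,\qquad
\|v\|_j^2=\langle H_jv,v\rangle,\qquad
J(v_1,\dots,v_q)=\int_{\R^d}\prod_jv_j\D x,
\]
and consider the variational problem
\begin{equation}\label{eq:var}
S=\sup\{J(v):v\in\X,\ \|v_j\|_j=1\text{ for all }j\}.
\end{equation}
We call a positive solution $u$ a \emph{ground state} if
$(u_j/\|u_j\|_j)_j$ attains $S$. The following facts are standard; for
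quadratic systems compare \cite{CDS,HOT,Pom,ZZS}. A proof in our
setting is included in Appendix \ref{app:A}.

\begin{theorem}\label{thm:basic}
Assume \eqref{eq:sub}.

(1) (Existence) Every nonnegative maximizing sequence for
\eqref{eq:var} has a subsequence which converges in $\X$ after
translations. System \eqref{eq:sys} has a ground state.

(2) (Regularity and decay) The components of a positive solution are
smooth and strictly positive. They and all their derivatives decay
exponentially.

(3) (Second variation) Let $u$ be a ground state, and let $\xi\in\X$
satisfy $\langle H_ju_j,\xi_j\rangle=0$ for every $j$. Then
\[
\sum_j\sum_{i\ne j}\int_{\R^d}\xi_i\xi_j\prod_{l\ne i,j}u_l\D x
\le\sum_j\|\xi_j\|_j^2 .
\]
\end{theorem}

\subsection{Main results}

We ask whether the positive solution is unique, and whether the kernel
of its linearization is generated by the symmetries. Without
uniqueness, variational arguments only yield statements about the set
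of all ground states. Nondegeneracy is the usual starting point of
modulation theory for \eqref{eq:3w}.

If all the operators $H_j$ are equal, then the components of a positive
solution coincide, and uniqueness is a case of Kwong's theorem
\cite{Kw}. For \eqref{eq:shg} with $d=1$, uniqueness was proved by
Lopes \cite{Lo}. The limiting case $d=3$, $A=A'=I$, $\omega'=0$ of
\eqref{eq:shg} is the Choquard equation, for which uniqueness is due to
Lieb \cite{Lieb} and nondegeneracy to Lenzmann \cite{Le}. Quadratic
systems in dimension $d\ge2$ were studied by Hayashi, Ozawa and Tanaka
\cite{HOT}, by Zhao, Zhao and Shi \cite{ZZS}, and by Colin, Di Menza
and Saut \cite{CDS}. The published uniqueness results for $d\ge2$ that
we are aware of concern special values of the parameters, or
perturbations of them. Our first theorem has no such restriction.

\begin{theorem}\label{thm:unique}
Assume \eqref{eq:sub}. For all positive definite $A_1,\dots,A_q$ and
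all $\omega_1,\dots,\omega_q>0$, system \eqref{eq:sys} has exactly one
positive solution up to translations. After a translation, all its
components are even and have strictly positive Fourier transforms.
\end{theorem}

No symmetry or minimality of the solution is assumed. A positive
solution $(u,v)$ of \eqref{eq:shg} gives the positive solution
$(u,u,v)$ of \eqref{eq:sys}. Conversely, if $H_1=H_2$, then the even
solution of \eqref{eq:sys} satisfies $u_1=u_2$ by uniqueness. Thus
\emph{system \eqref{eq:shg} has exactly one positive solution up to
translations, for all $A,A',\omega,\omega'$ and all $d\le5$.}

The classical route to such a theorem has two steps, and both meet an
obstacle here. The method of moving planes \cite{BS} needs reflections
that commute with all the $H_j$, and three generic matrices admit none.
Even for isotropic systems, the reduction to ordinary differential
equations leaves a shooting problem with several parameters.

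We use a probabilistic representation instead. Iterating the integral
form of \eqref{eq:sys} attaches to every positive solution a random
field on the $q$-regular tree. It has a position in $\R^d$ at each
vertex and a heat kernel time on each edge. We first show that, given
the times, the positions are centered Gaussian variables (Theorem
\ref{thm:gauss}). Once they are integrated out, the logarithms of the
times interact through a convex potential. This convexity allows us to
couple the fields of any two solutions so that their times agree
(Proposition \ref{prop:coupling}).

The ingredients come from statistical mechanics. The correspondence
between solutions of fixed point equations and Markov fields on trees
is due to Spitzer \cite{Sp} and Zachary \cite{Za}. The coupling of
Langevin dynamics for convex interactions is the method of Funaki and
Spohn \cite{FS}. We also use the transfer current projection and the
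mass transport principle, for which see Lyons and Peres \cite{LP}.
Convexity in the logarithms of the variances of Gaussian mixtures was
exploited in convex geometry by Eskenazis, Nayar and Tkocz \cite{ENT}.

We turn to the linearization. For a positive solution $u$, write
\[
F_j=\prod_{l\ne j}u_l,\qquad F_{ij}=\prod_{l\ne i,j}u_l,\qquad Z=J(u),
\]
and define operators on $\X$ by
\begin{equation}\label{eq:L}
(\cL_\pm\xi)_j=H_j\xi_j\mp\sum_{i\ne j}F_{ij}\xi_i .
\end{equation}

\begin{theorem}\label{thm:nondeg}
The solution $u$ of Theorem \ref{thm:unique} is nondegenerate:
\[
\Ker\cL_+=\spn\{\partial_{x_1}u,\dots,\partial_{x_d}u\}.
\]
\end{theorem}

The same follows for \eqref{eq:shg}, since a solution $(\xi,\eta)$ of
its linearization gives $(\xi,\xi,\eta)\in\Ker\cL_+$. The proof
combines a correlation inequality of the type of Griffiths and Ginibre
\cite{Gi} with a Perron--Frobenius argument and the scaling identity.

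\begin{remark}
(1) After conjugating the third component, the complex profile
equation of \eqref{eq:3w} is $H_ju_j=\prod_{i\ne j}\bar u_i$. Its
linearization acts by $\cL_+$ on real parts and by $\cL_-$ on imaginary
parts. For $\xi_j=\theta_ju_j\in C_c^\infty$, integration by parts
gives
\[
\langle\cL_-\xi,\xi\rangle
=\sum_j\int u_j^2\,A_j\nabla\theta_j\cdot\nabla\theta_j\D x
+\int\Big(\sum_j\theta_j\Big)^2\prod_lu_l\D x .
\]
By Fatou's lemma this holds with $\ge$ for all $\xi\in\X$. Hence
$\Ker\cL_-$ consists of the vectors $(c_ju_j)_j$ with $\sum_jc_j=0$.
So the kernel of the full linearization is generated by translations
and phase rotations.

(2) The even positive solution depends analytically on
$(A_j,\omega_j)_j$ over the whole parameter range. Indeed, it is a
ground state, so it depends continuously on the parameters by Theorem
\ref{thm:basic}(1) and uniqueness. By Theorem \ref{thm:nondeg}, the
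implicit function theorem applies in the space of even functions, and
continuity identifies the local analytic branch with the positive
solution. This combination of compactness with the implicit function
theorem is the one used in \cite{Le,Xi}.

(3) Our proofs use that the interaction is a single monomial. For a sum
of two powers, uniqueness can fail even for one equation \cite{DPG}.
\end{remark}

Section \ref{sec:gauss} constructs the random field and proves its
Gaussian structure. Theorems \ref{thm:unique} and \ref{thm:nondeg} are
proved in Section \ref{sec:proofs}. Appendix \ref{app:A} contains the
proof of Theorem \ref{thm:basic}, and Appendix \ref{app:B} contains the
monotonicity lemma that expresses the convexity mentioned above.

We write $\gamma_\Sigma$ for the centered Gaussian density on $\R^d$
with covariance $\Sigma$, and we put $B_j=2A_j$. The Green function of
$H_j$ is then
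\[
G_j=\int_0^\infty e^{-\omega_jt}\gamma_{tB_j}\D t>0,
\]
and \eqref{eq:sys} reads $u_j=G_j*F_j$. The Fourier transform is
$\hat v(k)=\int e^{-ik\cdot x}v(x)\D x$. A positive solution is called
\emph{centered} if $\int x\prod_ju_j\D x=0$. Every positive solution
has a centered translate.

\section{Gaussian analysis}\label{sec:gauss}

Let $\Gamma$ be the group generated by $s_1,\dots,s_q$ with the only
relations $s_j^2=1$, and let $o$ be its identity. Its Cayley graph is
the $q$-regular tree. We denote the edge set by $E$. The edge
$e=\{v,vs_j\}$ has \emph{color} $j$, and for such an edge we put
$B_e=B_j$ and $\omega_e=\omega_j$. Left multiplication by $\Gamma$
preserves colors. The element $s_j$ exchanges the endpoints of the edge
$e_j=\{o,s_j\}$. We orient the edges arbitrarily, and we write
$\nabla_ez$ for the increment of $z:\Gamma\to\R^d$ along $e$.

A \emph{configuration} is a pair
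$(x,\tau)\in(\R^d)^\Gamma\times\R^E$. We always write
$t_e=\exp\tau_e$. Given a positive solution $u$, we define a
probability measure $\PP$ on configurations as follows. For each finite
subtree $Y$, the variables $x_v$ and $t_e$ indexed by the vertices and
edges of $Y$ have the joint density
\begin{equation}\label{eq:P}
\frac1Z\prod_{e\subset Y}e^{-\omega_et_e}\gamma_{t_eB_e}(\nabla_ex)
\prod_{\substack{v\in Y,\ 1\le j\le q\\ vs_j\notin Y}}u_j(x_v).
\end{equation}
A leaf attached by an edge of color $j$ carries the weight $F_j$.
Integrating out this leaf and this edge produces $G_j*F_j=u_j$. So the
densities are consistent, and $\PP$ exists by Kolmogorov's theorem. It
is $\Gamma$-invariant.

For $\tau\in\R^E$ and $z:\Gamma\to\R^d$, put
\[
D_\tau z=\big((t_eB_e)^{-1/2}\nabla_ez\big)_{e\in E},
\qquad \zeta=D_\tau x .
\]
Let $P(\tau)$ be the orthogonal projection of $\ell^2(E;\R^d)$ onto the
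closure of
\[
\{D_\tau z: z\text{ has finite support}\}.
\]
For a finite set $\Lambda\subset\Gamma$, let $\cG_\Lambda$ be the
$\sigma$-field generated by all the $\tau_e$ and by the $x_v$ with
$v\notin\Lambda$. Let $\cG=\bigcap_\Lambda\cG_\Lambda$. This section
establishes the following result.

\begin{theorem}\label{thm:gauss}
Let $u$ be a centered positive solution.

(1) Given $\cG$, the field $x$ is centered Gaussian. Its covariance is
a function of $\tau$, and this function does not depend on $u$. The
conditional covariance of $\zeta$ is $P(\tau)$.

(2) The law of $\tau$ determines $u$ among centered positive solutions.

(3) Each $u_j$ is even, and $\hat u_j>0$.
\end{theorem}

\subsection{The Gibbs property and moment estimates}

Fix finitely many of the variables $x_v$ and $t_e$. If $Y$ is large,
they do not occur in the last product in \eqref{eq:P}. Hence their
conditional density, given all other variables, is proportional to the
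product of the finitely many factors
$e^{-\omega_et_e}\gamma_{t_eB_e}(\nabla_ex)$ in which they occur. We
call this the \emph{Gibbs property}.

For an edge $e=\{v,w\}$ of color $j$, the density of $(x_v,x_w,t_e)$ is
\begin{equation}\label{eq:edge}
Z^{-1}e^{-\omega_jt_e}\gamma_{t_eB_j}(x_v-x_w)F_j(x_v)F_j(x_w).
\end{equation}

\begin{lemma}\label{lem:mom}
The variables $x_v$, $\zeta_e$, $t_e$ and $\tau_e$ belong to $L^r(\PP)$
for every $r<\infty$. Moreover, $t_e^{-1/2}\in L^{3/2}(\PP)$.
\end{lemma}

\begin{proof}
By \eqref{eq:edge} and Theorem \ref{thm:basic}(2), the density of
$(x_v,\zeta_e,t_e)$ is at most
$C\exp(-c|x_v|-|\zeta_e|^2/2-\omega_et_e)$.
\end{proof}

\subsection{The conditional mean}

\begin{lemma}\label{lem:mean}
If $u$ is centered, then $\E[x_v\mid\cG]=0$ for every $v\in\Gamma$.
\end{lemma}

\begin{proof}
Put $h_v=\E[x_v\mid\cG]$ and $M_j=(t_{e_j}B_j)^{-1}$. By the Gibbs
property, the conditional density of $x_o$ given $\cG_{\{o\}}$ is
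proportional to
\[
\exp\Big(-\frac12\sum_j(x_o-x_{s_j})\cdot M_j(x_o-x_{s_j})\Big).
\]
Hence the integrable vector $\sum_jM_j(x_o-x_{s_j})$ has conditional
mean zero. The $M_j$ are $\cG$-measurable, and so
\begin{equation}\label{eq:harm}
\sum_jM_j(h_o-h_{s_j})=0 .
\end{equation}
By Lemma \ref{lem:mom} and Jensen's inequality, $h_o$ and
$M_j^{1/2}(h_o-h_{s_j})$ lie in $L^6$, while $M_j^{1/2}\in L^{3/2}$.
Thus $h_o\cdot M_j(h_o-h_{s_j})$ is integrable. The action of $s_j$
preserves $\PP$, $\cG$ and $M_j$, and it exchanges $h_o$ and $h_{s_j}$.
Therefore
\[
\E\big[h_o\cdot M_j(h_o-h_{s_j})\big]
=\tfrac12\E\big[(h_o-h_{s_j})\cdot M_j(h_o-h_{s_j})\big].
\]
By \eqref{eq:harm}, the sum of these numbers over $j$ is zero. Hence
$h_o=h_{s_j}$ for all $j$. By invariance, $h_v=h_o$ for all $v$, almost
surely.

Let $a=s_1s_2$. By \eqref{eq:P}, $(x_{a^n})_{n\ge0}$ is a stationary
Markov chain with a strictly positive transition density. It is
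therefore ergodic, and $N^{-1}\sum_{n<N}x_{a^n}\to\E x_o=0$ in $L^2$.
The conditional expectation of this average given $\cG$ is $h_o$ for
every $N$. So $h_o=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:gauss}}

(1) Let $D_\Lambda$ be the restriction of $D_\tau$ to functions
supported in the finite set $\Lambda$. It is injective. By the Gibbs
property, $(x_v)_{v\in\Lambda}$ is Gaussian given $\cG_\Lambda$, with
covariance $(D_\Lambda^*D_\Lambda)^{-1}$. The conditional covariance of
$\zeta$ is therefore
\[
P_\Lambda(\tau)=D_\Lambda(D_\Lambda^*D_\Lambda)^{-1}D_\Lambda^*,
\]
which is the orthogonal projection onto the range of $D_\Lambda$.

Let $\Lambda$ increase to $\Gamma$ along a sequence. Then $P_\Lambda$
increases strongly to $P$. For any finite family of the $x_v$, the
conditional means, covariances and characteristic functions converge
almost surely to those given $\cG$, by the backward martingale theorem.
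The limiting mean is zero by Lemma \ref{lem:mean}, and the limiting
covariance is $\lim(D_\Lambda^*D_\Lambda)^{-1}$. This proves (1).

(2) By (1), the law of $\tau$ determines $\PP$. By \eqref{eq:edge},
$\PP$ determines the positive functions $Z^{-1/2}F_j$. Hence it
determines $\tilde u_j=Z^{-1/2}u_j$. Finally
$J(\tilde u)=Z^{1-q/2}$ determines $Z$, because $q>2$.

(3) By (1), the density \eqref{eq:edge} is unchanged under
$(x_v,x_w)\mapsto(-x_v,-x_w)$. So $F_j$ and $u_j$ are even.

For an edge $e$ of color $j$ and for $y\in\R^d$, define
\begin{equation}\label{eq:C}
C_{e,y}
=\frac{\gamma_{t_eB_e}(\nabla_ex-y)+\gamma_{t_eB_e}(\nabla_ex+y)}
{2\gamma_{t_eB_e}(\nabla_ex)}
=e^{-\|\eta_{e,y}\|^2/2}\cosh\langle\eta_{e,y},\zeta\rangle .
\end{equation}
Here $\eta_{e,y}\in\ell^2(E;\R^d)$ equals $(t_eB_e)^{-1/2}y$ on $e$ and
vanishes elsewhere. By (1),
\begin{equation}\label{eq:c}
c_{e,y}(\tau):=\E[C_{e,y}\mid\tau]
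=\exp\big(-\tfrac12\|(1-P)\eta_{e,y}\|^2\big)
=\exp\big(-\tfrac12\,y\cdot K_e(\tau)y\big),
\end{equation}
where the nonnegative matrix $K_e(\tau)$ is given by
\begin{equation}\label{eq:K}
y\cdot K_e(\tau)y=\inf_z\sum_{f\in E}
t_f^{-1}\big|B_f^{-1/2}(y\mathbf 1_{f=e}-\nabla_fz)\big|^2 .
\end{equation}
The infimum runs over finitely supported $z$. On the other hand,
\eqref{eq:edge} and evenness give
\begin{equation}\label{eq:a}
a_{j,y}:=\E C_{e,y}=Z^{-1}(u_j*F_j)(y).
\end{equation}
This function of $y$ is integrable. By \eqref{eq:c}, $K_e$ is thus
invertible almost surely, and $u_j*F_j$ is an integrable mixture of
centered Gaussians. Its Fourier transform $\hat G_j\hat F_j^2$ is
therefore strictly positive. Since $\hat F_j$ is real and continuous
and $\hat F_j(0)>0$, we get $\hat F_j>0$. Hence
$\hat u_j=\hat G_j\hat F_j>0$. \qed

\section{Proofs of main results}\label{sec:proofs}

Both main theorems rest on the following proposition. A \emph{tail
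event} is a Borel set of configurations which is unaffected by changing
finitely many coordinates.

\begin{proposition}\label{prop:coupling}
Let $u$ and $u'$ be centered positive solutions of \eqref{eq:sys},
possibly equal, with measures $\PP$ and $\PP'$. There is a coupling of
$(x,\tau)\sim\PP$ and $(x',\tau')\sim\PP'$ such that

(1) every tail event of $(x,\tau)$ is independent of every tail event
of $(x',\tau')$;

(2) $\tau=\tau'$ almost surely.
\end{proposition}

We postpone its proof and deduce uniqueness first.

\begin{proof}[Proof of Theorem \ref{thm:unique}]
A positive solution exists by Theorem \ref{thm:basic}(1). Take two
positive solutions, and translate them so that they are centered. By
Proposition \ref{prop:coupling}(2), they give the same law to $\tau$.
They are therefore equal, by Theorem \ref{thm:gauss}(2). The remaining
assertions are Theorem \ref{thm:gauss}(3).
\end{proof}

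To prove the proposition, we need the logarithmic derivative of the law
of $\tau$. By the Gibbs property, the conditional density of $\tau_e$
given all other variables is proportional to
$t_ee^{-\omega_et_e}\gamma_{t_eB_e}(\nabla_ex)$. Its logarithmic
derivative in $\tau_e$ is $-\sigma_e$, where
\[
\sigma_e=\omega_et_e-1+\tfrac d2-\tfrac12|\zeta_e|^2\in L^2(\PP).
\]
Let $P_{ef}$ be the $d\times d$ blocks of $P$, and put
$\kappa_e(\tau)=\tr P_{ee}(\tau)$. Theorem \ref{thm:gauss}(1) gives
\begin{equation}\label{eq:b}
\E[\sigma_e\mid\cG]=b_e(\tau),\qquad\text{where}\quad
b_e(\tau)=\omega_et_e-1+\tfrac d2-\tfrac12\kappa_e(\tau).
\end{equation}
The function $b_e$ is the same for all solutions.

\begin{proof}[Proof of Proposition \ref{prop:coupling}]
\emph{Step 1. An optimal coupling.}
Let $\mathcal C$ be the set of couplings of $\PP$ and $\PP'$ which
satisfy (1) and are invariant under the diagonal action of $\Gamma$. It
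contains the product measure. It is tight, since the marginals are
fixed.

It is also weakly closed. Indeed, bounded Borel functions $\varphi$ and
$\varphi'$ can be approximated in $L^1(\PP)$ and $L^1(\PP')$ by
continuous functions with the same bounds. Hence the expectation of
$\varphi(x,\tau)\varphi'(x',\tau')$ is weakly continuous on the set of
couplings, and (1) passes to limits. So does invariance.

Put $\delta=\tau-\tau'$. The cost $\sum_j\E\,\delta_{e_j}^2$ is finite
by Lemma \ref{lem:mom}, and it is lower semicontinuous. From now on we
fix a coupling that minimizes it over $\mathcal C$.

\emph{Step 2. A local update.}
Fix a color $j$, an integer $n\ge1$ and a number $s>0$. For an edge $e$
of color $j$, let $\Lambda(e)$ be the set of vertices within distance
$n$ of an endpoint of $e$. Condition on all variables except $\tau_e$
and $(x_v)_{v\in\Lambda(e)}$, and integrate out the latter. The
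resulting conditional density of $\tau_e$ has the form $e^{-V}$ with
$V$ smooth. Differentiation of the Gaussian integral shows that
\[
\partial V(\tau_e)=\E[\sigma_e\mid\cG_{\Lambda(e)}]=:b_e^n .
\]

The \emph{update at $e$} consists of two operations. First, starting
from $\tau_e$, run the diffusion
\begin{equation}\label{eq:sde}
\mathrm d\tau_e(r)=-\partial V(\tau_e(r))\D r+\sqrt2\D W_e(r)
\end{equation}
up to time $s$. Then resample $(x_v)_{v\in\Lambda(e)}$ from its
conditional Gaussian law with the new value of $\tau_e$.

Since $e^{-V}$ is integrable, $e^V$ is not integrable on either
half-line. So the diffusion does not explode, and it has the stationary
density $e^{-V}$. The update thus preserves the conditional law of the
variables that it changes. Consequently it preserves the measure
$\mathbf 1_A\PP$ for every tail event $A$.

\emph{Step 3. An invariant update.}
Give the edges of color $j$ independent uniform labels. Select an edge
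if its label exceeds all other labels within distance $2n+2$. Each edge
of color $j$ is selected with the same probability $p>0$. Update both
configurations at all selected edges, using in \eqref{eq:sde} the same
Brownian motion $W_e$ for both. The labels, the Brownian motions and
the resampling variables are independent of each other and of the
original pair.

By the Gibbs property, no update reads or changes a variable that is
changed by another update. Each finite set of coordinates is affected
by finitely many updates. So the simultaneous update also preserves
$\mathbf 1_A\PP$ for every tail event $A$. In particular it preserves
$\PP$. Applying this to $A$ and to its complement, we see that the
value of $\mathbf 1_A$ is almost surely unchanged. The same holds for
$\PP'$. The construction commutes with $\Gamma$, and hence the law of
the updated pair belongs to $\mathcal C$.

Let $e=e_j$. The update changes the cost by
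$p\,\E[\delta_e(s)^2-\delta_e(0)^2]$, and this is nonnegative by
minimality. The noise cancels in $\delta_e(r)=\tau_e(r)-\tau'_e(r)$.
Writing $b_e^n(r)=\partial V(\tau_e(r))$, and likewise for the second
configuration, we obtain
\[
\int_0^s\E\big[\delta_e(r)\big(b_e^n(r)-b_e^{\prime\,n}(r)\big)\big]\D r
\le0 .
\]
Each of the four processes $\tau_e$, $\tau_e'$, $b_e^n$,
$b_e^{\prime\,n}$ has continuous paths and a finite $L^2$ norm that is
constant in $r$. So each is continuous in $L^2$. Dividing by $s$ and
letting $s\to0$ gives $\E[\delta_e(b_e^n-b_e^{\prime\,n})]\le0$.

As $n\to\infty$, the backward martingale theorem and \eqref{eq:b} give
$b_e^n\to b_e(\tau)$ and $b_e^{\prime\,n}\to b_e(\tau')$ in $L^2$. Thus
\begin{equation}\label{eq:first}
\E\big[\delta_{e_j}\big(b_{e_j}(\tau)-b_{e_j}(\tau')\big)\big]\le0,
\qquad j=1,\dots,q.
\end{equation}

\emph{Step 4. Conclusion.}
Sum \eqref{eq:first} over $j$ and insert the formula for $b_e$. By
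Lemma \ref{lem:kappa}(2),
\[
\sum_j\omega_j\,\E\big[\delta_{e_j}(t_{e_j}-t'_{e_j})\big]
\le\frac12\sum_j\E\big[\delta_{e_j}
\big(\kappa_{e_j}(\tau)-\kappa_{e_j}(\tau')\big)\big]\le0 .
\]
The exponential function is strictly increasing and $\omega_j>0$. Hence
$\delta_{e_j}=0$ almost surely for all $j$. By invariance, $\delta=0$.
\end{proof}

We prepare the proof of Theorem \ref{thm:nondeg} with a correlation
inequality. From now on $u$ is the centered positive solution. We use
the continuous FKG inequality \cite{FKG,KRi} in the following form. If
$\nu$ is a positive $C^2$ probability density on $\R^m$ with
$\partial_\alpha\partial_\beta\log\nu\ge0$ for $\alpha\ne\beta$, then
any two bounded, coordinatewise nondecreasing functions have
nonnegative covariance under $\nu$.

\begin{lemma}\label{lem:cov}
For distinct edges $e,f$ and all $y,y'\in\R^d$, we have
\[
\Cov(C_{e,y},C_{f,y'})\ge0 .
\]
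\end{lemma}

\begin{proof}
By \eqref{eq:C} and Theorem \ref{thm:gauss}(1),
\[
\E[C_{e,y}C_{f,y'}\mid\tau]
=c_{e,y}\,c_{f,y'}\cosh\langle\eta_{e,y},P\eta_{f,y'}\rangle
\ge c_{e,y}\,c_{f,y'} .
\]
By \eqref{eq:c} and \eqref{eq:K}, the functions $c=c_{e,y}$ and
$c'=c_{f,y'}$ take values in $(0,1]$ and are nondecreasing in every
coordinate of $\tau$. It suffices to show that
$\E[cc']\ge\E c\,\E c'$.

Let $I\subset E$ be finite, and let $\nu$ be the conditional law of
$\tau_I$ given $\tau_{E\setminus I}$. Take $\alpha\in I$ and
$\varphi\in C_c^\infty(\R^I)$. Integration by parts in $\tau_\alpha$,
with all other variables fixed, and \eqref{eq:b} give
\[
\E[\partial_\alpha\varphi\mid\tau_{E\setminus I}]
=\E[\varphi\,\sigma_\alpha\mid\tau_{E\setminus I}]
=\E[\varphi\,b_\alpha\mid\tau_{E\setminus I}].
\]
So, almost surely, $\partial_\alpha\nu=-b_\alpha\nu$ in the sense of
distributions for every $\alpha\in I$. By Lemma \ref{lem:kappa}(1), the
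$b_\alpha$ are smooth in $\tau_I$. It follows that $\nu$ has a smooth
density. This density is positive, by uniqueness for linear ordinary
differential equations along lines. The same lemma gives
\[
\partial_\alpha\partial_\beta\log\nu
=\tfrac12\partial_\beta\kappa_\alpha\ge0
\qquad\text{for }\alpha\ne\beta .
\]
The FKG inequality now yields
\[
\E[cc']\ge\E\big[\,\E[c\mid\tau_{E\setminus I}]\;
\E[c'\mid\tau_{E\setminus I}]\,\big].
\]

By Proposition \ref{prop:coupling} with $u'=u$, a tail event that
depends only on $\tau$ is independent of itself. So it has probability
$0$ or $1$. As $I$ increases to $E$, the two conditional expectations
therefore converge to $\E c$ and $\E c'$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:nondeg}]
Equip $\X$ with the inner product
$(\xi,\xi')=\sum_j\langle H_j\xi_j,\xi_j'\rangle$, and define
\[
(T\xi)_j=G_j*\sum_{i\ne j}F_{ij}\xi_i .
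\]
The functions $F_{ij}=F_{ji}$ are bounded and decay at infinity, so $T$
is self-adjoint and compact. We have $\Ker\cL_+=\Ker(1-T)$.
Differentiating \eqref{eq:sys} shows that this kernel contains the
functions $\partial_{x_m}u$. Since $u$ is even, we may treat odd and
even functions separately.

\emph{Step 1. Odd functions.}
Let $\xi\in\X$ be odd. Since $\hat u_j>0$, we can write
$\hat\xi_j=\sqrt{-1}\,\hat u_j\varphi_j$ with $\varphi_j$ real, odd and
locally square integrable. The symbol of $H_j$ is $\hat F_j/\hat u_j$,
and $\hat F_j$ is a multiple of the convolution of the $\hat u_l$ with
$l\ne j$. Plancherel's formula therefore gives
\[
(\xi,\xi)=\int\sum_j\varphi_j(k_j)^2\D\mu,\qquad
(\xi,T\xi)=-\int\sum_j\sum_{i\ne j}\varphi_i(k_i)\varphi_j(k_j)\D\mu .
\]
Here $k_q=-k_1-\dots-k_{q-1}$ and
\[
\mathrm d\mu=(2\pi)^{-d(q-1)}\prod_{l=1}^q\hat u_l(k_l)
\D k_1\cdots\mathrm dk_{q-1}.
\]
Thus $(\xi,(1-T)\xi)=\int(\sum_j\varphi_j(k_j))^2\D\mu$.

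If $T\xi=\xi$, then $\sum_j\varphi_j(k_j)=0$ almost everywhere on the
subspace $\sum_jk_j=0$. Differentiating in the sense of distributions,
we get $\nabla\varphi_i(k_i)=\nabla\varphi_j(k_j)$. Since $q\ge3$, the
variables $k_i$ and $k_j$ can be chosen independently. So all these
gradients equal one constant vector $a$. By oddness
$\varphi_j(k)=a\cdot k$, that is, $\xi=a\cdot\nabla u$.

\emph{Step 2. A positivity property on even functions.}
Let $\theta_{j,y}\in\X$ have $j$-th component
$\frac12(u_j(\cdot+y)+u_j(\cdot-y))$ and all other components zero.
Then $T\theta_{j,0}=\sum_{i\ne j}\theta_{i,0}$. So the span of the
$\theta_{j,0}$ is invariant under $T$, with eigenvalues $q-1$ and $-1$.
Neither equals $1$. Let $\X_0$ be the orthogonal complement of this
span in the space of even functions. It is invariant under $T$. It
remains to prove that
\[
\rho:=\big\|T|_{\X_0}\big\|<1 .
\]

Put $\psi_{j,y}=\theta_{j,y}-a_{j,y}\theta_{j,0}$. By \eqref{eq:a},
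$\psi_{j,y}\in\X_0$. Moreover,
\begin{equation}\label{eq:pair}
(\xi,\psi_{j,y})=(\xi_j*F_j)(y)\qquad\text{for }\xi\in\X_0 .
\end{equation}
Since $\hat F_j>0$, the vectors $\psi_{j,y}$ span a dense subspace of
$\X_0$. We claim that
\begin{equation}\label{eq:pos}
(\psi_{j,y},T^n\psi_{i,y'})\ge0
\qquad\text{for all }n\ge1\text{ and all }i,j,y,y'.
\end{equation}

Indeed, $(\xi,T^n\xi')$ is the sum of the integrals
\begin{multline*}
\int\xi_{j_0}(x_1)\,F_{j_0j_1}(x_1)\,G_{j_1}(x_1-x_2)\,
F_{j_1j_2}(x_2)\cdots\\
\cdots G_{j_{n-1}}(x_{n-1}-x_n)\,F_{j_{n-1}j_n}(x_n)\,
\xi'_{j_n}(x_n)\D x_1\cdots\mathrm dx_n
\end{multline*}
over all sequences $j_0,\dots,j_n$ in which consecutive entries differ.
For $\xi=\theta_{j,y}$ and $\xi'=\theta_{i,y'}$, only sequences with
$j_0=j$ and $j_n=i$ contribute. For such a sequence, let $Y$ be a path
in the tree with edge colors $j_0,\dots,j_n$. Let $e$ and $f$ be its
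first and last edges. Multiply \eqref{eq:P} by $C_{e,y}C_{f,y'}$, and
integrate out the times and the two end vertices. This shows that the
displayed integral equals $Z\,\E[C_{e,y}C_{f,y'}]$.

Since $C_{e,0}=1$, the corresponding integral for $\xi=\psi_{j,y}$ and
$\xi'=\psi_{i,y'}$ equals $Z\Cov(C_{e,y},C_{f,y'})$. Lemma
\ref{lem:cov} now gives \eqref{eq:pos}.

\emph{Step 3. The spectral radius.}
Suppose that $\rho\ge1$. Let $\Pi_+$ and $\Pi_-$ be the spectral
projections of $T|_{\X_0}$ for the values $\rho$ and $-\rho$. By
compactness they are not both zero, and
\[
\rho^{-n}T^n-\Pi_+-(-1)^n\Pi_-\to0\qquad\text{on }\X_0 .
\]
Using \eqref{eq:pos} along even and along odd $n$, we find
\[
(\psi_{j,y},\Pi_+\psi_{i,y'})\ge|(\psi_{j,y},\Pi_-\psi_{i,y'})| .
\]
By density, $\Pi_+\ne0$, and $\xi=\Pi_+\psi_{i,y'}\ne0$ for some
$i,y'$. This vector satisfies $T\xi=\rho\xi$. By \eqref{eq:pair}, the
continuous functions $\xi_j*F_j$ are nonnegative, and they are not all
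zero. Consequently
\begin{equation}\label{eq:strict}
\sum_j\omega_j\int\xi_ju_j\D x
=\sum_j\omega_j\int G_j(y)\,(\xi_j*F_j)(y)\D y>0 .
\end{equation}

By Theorem \ref{thm:unique}, $u$ is a ground state. Theorem
\ref{thm:basic}(3) gives $(\xi,T\xi)\le(\xi,\xi)$. So $\rho=1$, and
$\cL_+\xi=0$. On the other hand, $\lambda^{2/(q-2)}u(\lambda x)$ solves
\eqref{eq:sys} with frequencies $\lambda^2\omega_j$. Differentiating at
$\lambda=1$ gives
\[
(\cL_+R)_j=-2\omega_ju_j,\qquad\text{where}\quad
R=x\cdot\nabla u+\tfrac2{q-2}\,u\in\X .
\]
Pairing with $\xi$ yields $\sum_j\omega_j\int\xi_ju_j\D x=0$. This
contradicts \eqref{eq:strict}. Hence $\rho<1$, and Theorem
\ref{thm:nondeg} follows.
\end{proof}

\appendix

\section{Proof of Theorem \ref{thm:basic}}\label{app:A}

(1) By \eqref{eq:sub}, $H^1$ embeds into $L^q$, and the embedding is
locally compact. So $0<S<\infty$. Let $(v^n)$ be a nonnegative
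maximizing sequence. Such sequences exist, because taking absolute
values preserves the norms and does not decrease $J$.

Tile $\R^d$ by unit cubes $Q$, and let $J_Q$ be the part of the
integral $J$ over $Q$. The H\"older and Sobolev inequalities give
$J_Q(v^n)^{2/q}\le C\sum_j\|v_j^n\|_{H^1(Q)}^2$. Summing over $Q$, we
obtain
\[
J(v^n)\le C\sup_QJ_Q(v^n)^{1-2/q}.
\]
After translations and along a subsequence, $v^n$ therefore converges
weakly to some $v$ with $J(v)>0$. In particular
$m_j=\|v_j\|_j^2\in(0,1]$ for all $j$.

Expand $J(v+(v^n-v))$. Each mixed term contains a fixed $L^q$ function
and a factor that tends to zero in $L^q_{\rm loc}$, and all factors are
bounded in $L^q$. So $J(v^n)=J(v)+J(v^n-v)+o(1)$. Also
$\|v_j^n-v_j\|_j^2\to1-m_j$. It follows that
\[
1\le\prod_j\sqrt{m_j}+\prod_j\sqrt{1-m_j}
\le\sqrt{m_1m_2m_3}+\sqrt{(1-m_1)(1-m_2)} .
\]
Since $\sqrt{m_1m_2}+\sqrt{(1-m_1)(1-m_2)}\le1$, we must have $m_3=1$.
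By symmetry all $m_j$ equal $1$, and $v^n\to v$ strongly. The maximizer
$v$ satisfies $SH_jv_j=\prod_{i\ne j}v_i$. Hence $S^{-1/(q-2)}v$ is a
ground state.

(2) The usual subcritical bootstrap shows that a positive solution is
smooth, is bounded and tends to zero at infinity. Since $u_j=G_j*F_j$
is not identically zero and $G_j>0$, we have $u_j>0$.

Put $U=\max_ju_j$ and $G=\sum_jG_j$, so that $U\le G*U^{q-1}$. Choose
$c>0$ such that $e^{c|x|}G_j$ and $e^{c|x|}\nabla G_j$ are integrable
for all $j$. For the weight $w_L=\exp(c\min\{|x|,L\})$ we get
\[
\|w_LU\|_\infty\le C\|w_LU^{q-1}\|_\infty
\le\tfrac12\|w_LU\|_\infty+C' .
\]
Here $C'$ does not depend on $L$, because $U^{q-2}\to0$ at infinity.
Letting $L\to\infty$ gives exponential decay of $u$. The decay of the
derivatives follows by induction from $\nabla u_j=\nabla G_j*F_j$.

(3) Testing \eqref{eq:sys} with $u_j$ gives $\|u_j\|_j^2=Z$. By the
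orthogonality conditions,
\begin{align*}
J(u+s\xi)&=Z+\frac{s^2}2\sum_j\sum_{i\ne j}
\int F_{ij}\xi_i\xi_j\D x+O(s^3),\\
\prod_j\|u_j+s\xi_j\|_j&=Z^{q/2}
\Big(1+\frac{s^2}{2Z}\sum_j\|\xi_j\|_j^2+O(s^4)\Big).
\end{align*}
The quotient of these expressions is maximal at $s=0$. This is the
asserted inequality. \qed

\section{Regularity and monotonicity of
\texorpdfstring{$\kappa$}{kappa}}\label{app:B}

Recall that $\kappa_e=\tr P_{ee}$. Let
$\pi_{ef}=\tr(P_{ef}P_{fe})$. These quantities do not depend on the
orientation of the edges, and they are equivariant under $\Gamma$.
Since $P$ is an orthogonal projection,
\[
\pi_{ef}=\pi_{fe}\ge0,\qquad \sum_f\pi_{ef}=\kappa_e\le d .
\]

\begin{lemma}\label{lem:kappa}
(1) For every $\tau\in\R^E$, the map
$\delta\mapsto\kappa_e(\tau+\delta)$ is smooth on $\ell^\infty(E)$, and
\begin{equation}\label{eq:der}
\frac{\mathrm d}{\mathrm ds}\kappa_e(\tau+s\delta)
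=\sum_f\pi_{ef}(\tau+s\delta)\,(\delta_f-\delta_e).
\end{equation}
In particular, $\partial_f\kappa_e=\pi_{ef}\ge0$ for $f\ne e$.

(2) Let $(\tau,\tau')$ be a random pair with a $\Gamma$-invariant law.
Suppose that $\delta=\tau-\tau'$ has integrable coordinates. Then
\[
\sum_j\E\big[\delta_{e_j}
\big(\kappa_{e_j}(\tau)-\kappa_{e_j}(\tau')\big)\big]\le0 .
\]
\end{lemma}

\begin{proof}
(1) Regard $\delta$ as a bounded multiplication operator. Let $\iota$
be the inclusion of the range of $P(\tau)$ into $\ell^2(E;\R^d)$, and
let $N=e^{-\delta/2}\iota$. Then
\[
P(\tau+\delta)=N(N^*N)^{-1}N^*,
\]
which is smooth in operator norm. For $P=P(\tau+s\delta)$,
differentiation gives
\[
\frac{\mathrm dP}{\mathrm ds}=P\delta P-\tfrac12(\delta P+P\delta).
\]
Taking the trace of the $(e,e)$ block proves \eqref{eq:der}.

(2) We use the mass transport identity
\begin{equation}\label{eq:mtp}
\sum_j\sum_{f\in E}m(e_j,f)=\sum_j\sum_{f\in E}m(f,e_j).
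\end{equation}
It holds for every nonnegative function $m$ on $E\times E$ that is
invariant under the diagonal action of $\Gamma$. It therefore also
holds for signed invariant $m$ when the sums converge absolutely. To
verify it, note that each edge of color $i$ equals $ae_i$ for exactly
two $a\in\Gamma$. So the left side is
$\frac12\sum_{i,j}\sum_am(e_j,ae_i)$. Now use
$m(e_j,ae_i)=m(a^{-1}e_j,e_i)$.

Assume first that $\delta$ is bounded by a deterministic constant. By
\eqref{eq:der}, \eqref{eq:mtp} and the symmetry of $\pi$,
\begin{align*}
\frac{\mathrm d}{\mathrm ds}\sum_j\E\,\kappa_{e_j}(\tau'+s\delta)&=0,\\
\frac{\mathrm d}{\mathrm ds}\sum_j
\E\big[\delta_{e_j}\kappa_{e_j}(\tau'+s\delta)\big]
&=-\frac12\sum_j\sum_f
\E\big[\pi_{e_jf}\,(\delta_f-\delta_{e_j})^2\big]\le0 .
\end{align*}

In the general case, let $\delta^L$ be the coordinatewise truncation of
$\delta$ to $[-L,L]$, and let $\tau^L=\tau'+\delta^L$. The bounded case
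gives
\begin{gather}
\sum_j\E\,\kappa_{e_j}(\tau^L)=\sum_j\E\,\kappa_{e_j}(\tau'),
\label{eq:B1}\\
\sum_j\E\big[\delta^L_{e_j}
\big(\kappa_{e_j}(\tau^L)-\kappa_{e_j}(\tau')\big)\big]\le0 .
\label{eq:B2}
\end{gather}
We have $\kappa_e=\sup_\Lambda\tr(P_\Lambda)_{ee}$, and each term in
the supremum is a continuous function of finitely many coordinates.
Since $\tau^L\to\tau$ coordinatewise, it follows that
\begin{equation}\label{eq:B3}
\liminf_{L\to\infty}\kappa_e(\tau^L)\ge\kappa_e(\tau).
\end{equation}
Fatou's lemma and \eqref{eq:B1} give
$\sum_j\E\,\kappa_{e_j}(\tau)\le\sum_j\E\,\kappa_{e_j}(\tau')$.
Exchanging $\tau$ and $\tau'$ shows that equality holds. Hence
\[
\sum_j\E\big[\kappa_{e_j}(\tau^L)-\kappa_{e_j}(\tau)\big]=0
\qquad\text{for every }L.
\]
By \eqref{eq:B3} and boundedness, the negative parts of these
differences tend to zero in $L^1$. So the positive parts do too. Thus
$\kappa_{e_j}(\tau^L)\to\kappa_{e_j}(\tau)$ in probability. The
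integrands in \eqref{eq:B2} are bounded by $d\,|\delta_{e_j}|$, and
letting $L\to\infty$ there proves (2).
\end{proof}

\end{document}
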